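\documentclass{amsart}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\l}{\lambda}
\newcommand{\g}{{\rm g}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\prtl}{\partial}
\newcommand{\Ai}{{\rm Ai}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\tM}{\widetilde M}
\newcommand{\la}{\lessapprox}

\title[Strichartz estimates in surfaces with curved boundary]
{On Strichartz estimates without boundary loss for Schr\"odinger operators
in compact surfaces with curved boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}
Throughout this paper $(M,\g)$ is a smooth compact Riemannian surface and
$\Delta$ is its Laplacian, with Dirichlet conditions if
$\prtl M\ne\varnothing$. We ask for which $s$ the solutions
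$u=e^{it\Delta}f$ of the Schr\"odinger equation
$(i\prtl_t+\Delta)u=0$ obey
\begin{equation}\label{E:strich}
\|u\|_{L^p([-T,T];L^q(M))}\le C\|f\|_{H^s(M)}\,.
\end{equation}
Here $H^s(M)$ is the domain of $(1-\Delta)^{s/2}$, and $(p,q)$ is a
Strichartz pair:
\begin{equation}\label{E:pair}
\frac1p+\frac1q=\frac12\,,\qquad 2<p\le\infty\,.
\end{equation}
For comparison, $s=0$ is allowed in the Euclidean plane, and
Bourgain~\cite{Bo} obtained every $s>0$ for $p=q=4$ on the standard torus.

When $\prtl M=\varnothing$, the theorem of Burq, G\'erard and
Tzvetkov~\cite{BGT} gives $s=\frac1p$; see also Staffilani and
Tataru~\cite{ST}. One shows that a solution of frequency $\l$ suffers no
loss on time intervals of length $\l^{-1}$, and adds up $\l$ such
estimates. Ivanovici~\cite{Iv1} did the same for strictly concave
boundaries.

For other boundaries the known losses are larger. Anton~\cite{An1} proved
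\eqref{E:strich} for $s>\frac3{2p}$, and Blair, Smith and Sogge~\cite{BSS}
for $s=\frac4{3p}$. Their later work~\cite{BSS2} treats exponents off
the line \eqref{E:pair}. The obstruction comes from the whispering gallery
modes of a convex boundary, which led the authors of \cite{BSS} to expect a
loss beyond $\frac1p$. On intervals of length $\l^{-1}$ such a loss does
occur. In the Friedlander model of a convex domain, gallery modes force a
factor $\l^{1/(6p)}$ \cite[Theorem 1.8]{Iv2}. Ivanovici conjectures that this
exponent is the correct one, and has made progress toward it in model cases
\cite{Iv3,Iv4}. Thus summation over short intervals can at best lead to
$s=\frac7{6p}$ in a convex domain.

We show that for $p\ge3$ the additional loss disappears over unit time.

\begin{theorem}\label{T:main}
Suppose that the geodesic curvature of $\prtl M$ vanishes nowhere. Then
\eqref{E:strich} holds for every Strichartz pair with $p\ge3$ and every
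$s>\frac1p$. If $2<p<3$, it holds for $s>\frac2p-\frac13$.
\end{theorem}

Nothing is assumed about the interior of $M$. In particular, on every smooth
planar domain with positively curved boundary the $L^4$ estimate holds for
$s>\frac14$. The exponent of \cite{BSS} is $\frac13$, and the limit of the
summation method is $\frac7{24}$. Although Theorem~\ref{T:main} improves on
$\frac4{3p}$ for all finite $p>2$, we do not know whether $s>\frac1p$
suffices for $2<p<3$. We do not treat Neumann conditions, and we make no claim
that $\frac1p$ is optimal.

For the cubic equation the restriction $p\ge 3$ causes no harm, because of
the following bilinear estimate.

\begin{theorem}\label{T:bilinear}
Let $M$ be as in Theorem~\ref{T:main}. For $j=1,2$ let
$u_j=e^{it\Delta}f_j$, where $f_j$ has $\sqrt{-\Delta}$-spectrum in
$[\l_j,2\l_j]$. Then for every $s>\frac12$,
$$
\|u_1u_2\|_{L^2([0,1]\times M)}+
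\l_1^{-1}\|u_2\nabla u_1\|_{L^2([0,1]\times M)}
\lesssim\min(\l_1,\l_2)^{s}\,\|f_1\|_{L^2}\|f_2\|_{L^2}\,.
$$
\end{theorem}

\begin{corollary}\label{C:nls}
On such $M$, the Dirichlet problem for $(i\prtl_t+\Delta)u=\pm|u|^2u$ is
locally well posed in $H^s(M)$ for $\frac12<s\le1$, and the flow is Lipschitz
on bounded sets of data.
\end{corollary}

This is the threshold obtained in \cite{BGT} for closed surfaces. For surfaces
with boundary, Jiang~\cite{Ji} proved both statements for $s>\frac23$.

The reason for Theorem~\ref{T:main} is as follows. At frequency $\l$, a wave
meeting a convex boundary at a small angle $\theta\ge\l^{-1/3}$ stays within
distance $\theta^2$ of it, and is reflected at time intervals $\theta/\l$.
No loss occurs on one such interval, so summation bounds the fourth power of
the $L^4$ norm by $\l/\theta$. This bound is wasteful unless the mass stays
concentrated along the boundary. But in that direction the wave evolves like a
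Schr\"odinger solution on a circle, and on a circle the $L^4$ estimate holds
for unit time without loss. At most times, then, the mass is shared among
$\theta^{-2}$ arcs of length $\theta^2$. This improves $\l/\theta$ to
$\l\theta$, which is less than the bound $\l$ for closed surfaces.

To make this rigorous we must follow the solution for about $\l$ circuits of
the boundary. We do so by expanding it in Airy quasimodes, and showing that
these capture all of the solution with $\theta\le\l^{-\delta}$.
The Airy ansatz goes back to Ludwig~\cite{Lu}, and the underlying normal form
to Melrose~\cite{Me}. Quasimodes of this type along a closed convex curve
were constructed by Lazutkin~\cite{La}, Skripnikov~\cite{Sk} and
Popov~\cite{Po}, and a local version is used for the wave equation in
\cite{ILLP}. The decomposition in $\theta$, with its time scale, comes from
Smith and Sogge~\cite{SS} and from \cite{BSS2}. The $L^4$ arguments are those of
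Zygmund~\cite{Zy} and Fefferman~\cite{Fe}.

Section 2 reduces Theorem~\ref{T:main} to estimates for a transverse part and a
gallery part of the solution. Section 3 constructs the quasimodes and proves
their completeness. The two parts are estimated in sections 4 and 5.
Section 6 proves Theorem~\ref{T:bilinear}, by combining the $L^4$ estimate
with the virial method of Planchon and Vega~\cite{PV} and Planchon~\cite{Pl}.

\subsection*{Notation}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the frequencies
and the data, and $X\approx Y$ if also $Y\lesssim X$. The spectrum of a
function always refers to $\sqrt{-\Delta}$. In sections 2--5 we fix a small
$\delta>0$ and a large $K$, on which constants may depend, and put
$\eta=\l^{-K}$. An \emph{exponent} denoted by $C$ is absolute. A quantity is
\emph{negligible} if it is $O(\l^C\eta)$, and $X\la Y$ means
$X\lesssim\l^{C\delta}Y$. Finally, $\psi$ is a fixed real Schwartz function on
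$\RR$ with $\psi\ge1$ on $[-1,1]$ and $\widehat\psi$ supported in $[-1,1]$.

\section{Reductions}

Since the conditions on $s$ are open, we may work on the time interval $[0,1]$
and assume that $\|f\|_{L^2}=1$ and that $f$ has spectrum in $[\l,2\l]$, with
$\l$ large. We must then prove that
\begin{equation}\label{E:dyadic}
\|u\|_{L^p([0,1];L^q(M))}\la\l^{\frac1p}+\l^{\frac2p-\frac13}\,.
\end{equation}

Each component of $\prtl M$ is strictly convex or strictly concave. To simplify
notation we suppose that there is exactly one convex component $\Gamma$, of
length $2\pi$. In general one repeats the construction below at each convex
component, replacing $\ZZ$ by $(2\pi/L)\ZZ$ if its length is $L$. Quasimodes
from different components have disjoint supports, and nothing else changes.

Attach a disc to $M$ along $\Gamma$ and extend the metric smoothly. The
resulting surface $\tM$ is closed or has strictly concave boundary, and we also
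write $\Delta$ for its (Dirichlet) Laplacian. By \cite{BGT} in the first case
and \cite[Theorem 1.3]{Iv1} in the second, if $F$ is a function on $\tM$ with
spectrum in $[\Lambda,2\Lambda]$, $\Lambda\ge1$, then for all Strichartz pairs
\begin{equation}\label{E:free}
\|e^{it\Delta}F\|_{L^p([0,\Lambda^{-1}];L^q(\tM))}\lesssim\|F\|_{L^2(\tM)}\,.
\end{equation}
We also recall Bernstein's inequality
$\|F\|_{L^\infty}\lesssim\Lambda^{2/q}\|F\|_{L^q}$, valid when the spectrum
lies in $[0,\Lambda]$. We use \eqref{E:free} in the following form.

\begin{lemma}\label{L:free}
Let $D\ge\l$, and let $w(t,\cdot)$ be functions on $\tM$ with spectrum in
$[0,\l^{1+\delta}]$. Then, with norms over $\RR\times\tM$,
$$
\|w\|_{L^2_tL^\infty_x}\la
D^{\frac12}\|w\|_{L^2}+D^{-\frac12}\|(i\prtl_t+\Delta)w\|_{L^2}\,.
$$
\end{lemma}

\begin{proof}
Apply \eqref{E:free} with $q=1/\delta$ to each dyadic piece, followed by the
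inequalities of Bernstein and H\"older. This gives
$\|e^{it\Delta}F\|_{L^2(I;L^\infty)}\la\|F\|_{L^2}$ if $|I|=D^{-1}$ and $F$ has
spectrum in $[0,\l^{1+\delta}]$. Duhamel's formula, starting from a time in $I$
at which $\|w(t)\|_{L^2}$ is least, then gives the lemma with all norms taken
over $I\times\tM$. Now square and sum over $I$.
\end{proof}

Sections 3--5 are devoted to the following result.

\begin{theorem}\label{T:split}
On $[0,1]\times M$ we can write, up to an error negligible in $L^\infty$,
$$
u=u_{\rm tr}+\sum_\theta\,(U_\theta^++U_\theta^-)\,,
$$
where $\theta$ takes $O(\log\l)$ values in $[\l^{-1/3},\l^{-\delta}]$. Each
term is $O(1)$ in $L^\infty_tL^2_x$, and
\begin{align}
\|u_{\rm tr}\|_{L^2_tL^\infty_x}&\la\l^{\frac12}\,,\label{E:tr}\\
\|U^\pm_\theta\|_{L^2_tL^\infty_x}&\la(\l/\theta)^{\frac12}\,,\label{E:gal2}\\
\|U^\pm_\theta\|_{L^4_{t,x}}&\la(\l\theta)^{\frac14}\,.\label{E:gal4}
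\end{align}
\end{theorem}

This implies \eqref{E:dyadic} by H\"older's inequality. Indeed, the
$L^p_tL^q_x$ norm of $u_{\rm tr}$ is $\la\l^{1/p}$. That of $U_\theta^\pm$ is
$\la(\l\theta)^{1/p}$ if $p\ge4$, and $\la\l^{1/p}\theta^{1-3/p}$ if $2<p\le4$.
The power of $\theta$ is nonnegative when $p\ge3$, and for $p<3$ we use
$\theta\ge\l^{-1/3}$.

\section{The Parametrix}

Near $\Gamma$ we use geodesic normal coordinates $y\in\RR/2\pi\ZZ$, $|r|<r_0$,
with $M$ given by $r\ge0$. Then
$$
\g=dr^2+J^2\,dy^2\,,\qquad J=1-\kappa(y)\,r+O(r^2)\,,\qquad\kappa>0\,.
$$
Put $\rho=(2\kappa)^{1/3}$. Let $\chi_0(r)$ be a smooth cutoff, equal to $1$
for $r\le r_0/2$ and supported in $r<r_0$, where $r_0$ is suitably small.
The zeros of the Airy function are denoted by $-\omega_m$, $m\ge1$. They satisfy
$$
2<\omega_m\approx m^{\frac23}\,,\qquad
\omega_{m+1}-\omega_m\approx m^{-\frac13}\,,\qquad
|\Ai'(-\omega_m)|\approx\omega_m^{\frac14}\,.
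$$

For complex functions $\Theta,Z$, and $z=-h^{-2/3}Z$, Airy's equation gives
\begin{equation}\label{E:ansatz}
(h^2\Delta+1)\bigl(e^{i\Theta/h}\Ai(z)\bigr)
=-e^{i\Theta/h}\bigl(E_1\,\Ai(z)+ih^{\frac13}E_2\,\Ai'(z)\bigr)\,,
\end{equation}
where, with the dot denoting the complex bilinear extension of $\g$,
$$
E_1=\nabla\Theta\cdot\nabla\Theta+Z\,\nabla Z\cdot\nabla Z-ih\Delta\Theta-1\,,
\qquad
E_2=2\,\nabla\Theta\cdot\nabla Z-ih\Delta Z\,.
$$

\begin{lemma}\label{L:formal}
For each $n$ there are polynomials $\Theta,Z$ in $(r,\zeta,ih)$, whose
coefficients are smooth real functions of $y\in\RR$, and a real polynomial
$P(\zeta,h)$, such that $\Theta-Py$ and $Z$ are $2\pi$-periodic in $y$ and,
with $d=|r|+|\zeta|+h$,
\begin{gather*}
E_1,E_2=O(d^n)\,,\qquad Z=\zeta-r\,(\rho+O(d))\,,\\
\Theta-Py=O(d)\,,\qquad\prtl_r\Theta=O(d)\,,\qquad
\prtl_y\Theta=1-\tfrac12\rho^2\zeta+O(d^2+h)\,.
\end{gather*}
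\end{lemma}

\begin{proof}
Give $r$ and $\zeta$ degree $1$ and $h$ degree $2$, and replace $J$ by its
Taylor series in $r$. We look for formal series
$$
Z=\sum_{j\ge1}Z_j\,,\qquad
\Theta=\int_0^y\Bigl(1+\sum_{j\ge1}a_j\Bigr)dy'+\int_0^r\sum_{j\ge1}b_j\,dr'\,.
$$
Here $Z_j,a_j,b_j$ are homogeneous of degree $j$ with periodic coefficients,
$a_j$ is independent of $r$, $Z_1=\zeta-\rho r$, and $Z_j|_{r=0}=0$ for
$j\ge2$. Then $E_1$ and $E_2$ have no terms of degree $0$. Their terms of
degree $1$ are
$$
2a_1+2\kappa r+\rho^2(\zeta-\rho r)\qquad\text{and}\qquad
-2\rho\,b_1-2\rho'r\,,
$$
which vanish if $a_1=-\frac12\rho^2\zeta$ and $b_1=-\rho'r/\rho$. Their terms
of degree $j\ge2$ are
$$
2a_j+\rho^2(Z_j+2r\prtl_rZ_j)-2\rho\zeta\,\prtl_rZ_j-R_j
\qquad\text{and}\qquad-2\rho\,b_j-R_j'\,,
$$
where $R_j$ depends only on the unknowns of index less than $j$, and $R_j'$ on
these and $Z_j$. Write $Z_j=\sum_{l=1}^jz_lr^l$. The coefficient of $r^l$,
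$l\ge1$, in the first expression is
$(2l+1)\rho^2z_l-2(l+1)\rho\zeta z_{l+1}$ plus a known term. Setting it to zero
determines $z_j,\dots,z_1$ in turn. The coefficient of $r^0$ then determines
$a_j$, and the second expression determines $b_j$. All of these are real
polynomials in $(r,\zeta,ih)$. We keep the terms with $j\le2n$, and let $P$ be
the mean in $y$ of $1+\sum a_j$.

It remains to see that $P$ is real. Fix $m$, put $\zeta=\omega_mh^{2/3}$, and
consider $V=\chi_0e^{i\Theta/h}\Ai(z)$ on $0\le y\le2\pi$, $r\ge0$. It vanishes
at $r=0$, decays exponentially in $h^{-2/3}r$, and satisfies
$(\Delta+h^{-2})V=O(h^{2n/3-2})$. By Green's formula, the flux
${\rm Im}\int\overline V\,\prtl_yV\,J^{-1}dr$ changes by $O(h^{2n/3-2})$ between
$y=0$ and $y=2\pi$. Its value at $0$ is $\approx h^{-1/3}$, and its value at
$2\pi$ is $e^{-4\pi\,{\rm Im}P/h}$ times that. Hence
${\rm Im}\,P(\omega_mh^{2/3},h)=O(h^{2n/3-2})$. Since $n$ is arbitrary, the
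untruncated series ${\rm Im}\,P(\omega h^{2/3},h)$ vanishes for each
$\omega=\omega_m$. The coefficient of each power of $h^{1/3}$ is a polynomial in
$\omega$ with infinitely many zeros, so ${\rm Im}\,P=0$.
\end{proof}

Note that $P=1-c_0\zeta+O(\zeta^2+h)$ with $c_0>0$. Given real
$k,\mu\approx\l$ with $|k-\mu|\lesssim\l^{1-2\delta}$, put $h=\mu^{-1}$, and let
$\zeta=O(\l^{-2\delta})$ be the small solution of $P(\zeta,h)=hk$. We define
$$
\omega(k,\mu)=\mu^{\frac23}\zeta\,,\qquad
V_{k,\mu}=\chi_0(r)\,e^{i\mu\Theta}\Ai(z)\,,\qquad
\phi_{k,\mu}=e^{i\mu\Theta}|_{r=0}\,.
$$
When $k$ is an integer, $V_{k,\mu}$ is a function on $M$, with boundary value
$\Ai(-\omega)\phi_{k,\mu}$ on $\Gamma$. Implicit differentiation gives
\begin{equation}\label{E:omega}
-\prtl_k\omega\approx\prtl_\mu\omega\approx\l^{-\frac13}\,.
\end{equation}
Separating the value of $\Theta$ at $h=0$, with $\sigma=hk$ held fixed, we can
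also write
\begin{equation}\label{E:phi}
\phi_{k,\mu}(y)=e^{iS(y,hk)/h}A(y,hk,h)\,,\qquad
\prtl_yS(y,1)=1\,,\qquad\prtl_y\prtl_\sigma S\approx1\,.
\end{equation}
Here $S$ is real and smooth, $A$ is smooth up to $h=0$ and nonvanishing, and
$A$ and $S-\sigma y$ are periodic in $y$.

Since ${\rm Im}\,\Theta=O(h)$ and ${\rm Im}\,Z=O(hr)$, we have
$|e^{i\mu\Theta}|\approx1$, $|{\rm Im}\,z|\lesssim\l^{-1/3}$ and
$|z|\lesssim\l^{2/3}$. The asymptotics of the Airy function therefore give
\begin{equation}\label{E:airy}
|\Ai^{(j)}(z)|\lesssim\l^{\frac j3}
\exp\bigl(-\tfrac23({\rm Re}\,z)_+^{3/2}\bigr)\,.
\end{equation}
For $r\ge0$ we also have ${\rm Re}\,z\ge-\omega+c\l^{2/3}r$. Let
$\mathfrak a=\exp(-\frac23(-\omega)_+^{3/2})$. The exponential in
\eqref{E:airy} is then at most $\mathfrak a$, and is
$O(\l^{-\infty}\mathfrak a)$ unless $r\lesssim\l^{-2\delta}$. We fix $n$ large
depending on $K$ and $\delta$, and conclude from \eqref{E:ansatz} that on $M$
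\begin{equation}\label{E:residual}
|V_{k,\mu}|\lesssim\mathfrak a\,,\qquad
|(\Delta+\mu^2)V_{k,\mu}|\lesssim\eta^4\mathfrak a\,.
\end{equation}
In the other direction,
\begin{equation}\label{E:lower}
|\Ai(-\omega)|\gtrsim\l^{-1}\mathfrak a\,
\min\bigl(1,\,\inf\nolimits_m|\omega-\omega_m|\bigr)\,.
\end{equation}

For integers $\l/4\le k\le8\l$ and $1\le m\le\l^{1-3\delta}$, define $\mu_{km}$
by $\omega(k,\mu_{km})=\omega_m$, and set
$$
v_{km}=\mu_{km}^{\frac13}\,\Ai'(-\omega_m)^{-1}\,V_{k,\mu_{km}}\,.
$$
We call the functions $v_{km}$ and $\overline{v_{km}}$ the \emph{gallery modes}.
There are $O(\l^2)$ of them. They vanish on $\prtl M$, and with $\mu=\mu_{km}$,
\begin{equation}\label{E:normal}
\prtl_rv_{km}|_\Gamma=-\mu\,\prtl_rZ\;\phi_{k,\mu}
=\mu\,(\rho+o(1))\,\phi_{k,\mu}\,.
\end{equation}
By a \emph{quasimode} of frequency $\mu\approx\l$ we mean a function
$w\in H^2(M)$, vanishing on $\prtl M$, with $\|w\|_{L^2}\lesssim\l^C$ and
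$\|(\Delta+\mu^2)w\|_{L^2}\lesssim\l^C\eta^4$. The gallery modes are examples.
The functions $V_{k,\mu}$ that violate the boundary condition will serve to
test arbitrary quasimodes.

\begin{lemma}\label{L:green}
Let $w$ be a quasimode of frequency $\mu$, and let $k$ be an integer with
$|k-\mu|\lesssim\l^{1-2\delta}$.

{\rm(a)} If $|\omega(k,\mu)-\omega_m|\ge\eta^2$ for all $m\ge1$, then
$\langle\prtl_rw,\phi_{k,\mu}\rangle_\Gamma$ is negligible.

{\rm(b)} If $|\omega(k,\mu)-\omega_m|\le\eta^2$ and $v_{km}$ is a gallery mode,
then $\langle w,v_{km}\rangle_M-\gamma\,\langle\prtl_rw,\phi_{k,\mu}\rangle_\Gamma$
is negligible for some $\gamma\approx\l^{-1}$.
\end{lemma}

\begin{proof}
For $|\mu'-\mu|\le\eta$, Green's formula and \eqref{E:residual} give
$$
(\mu'^2-\mu^2)\langle w,V_{k,\mu'}\rangle_M
=-\Ai(-\omega(k,\mu'))\,\langle\prtl_rw,\phi_{k,\mu'}\rangle_\Gamma
+O(\l^C\eta^4\mathfrak a)\,.
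$$
Part (a) follows by taking $\mu'=\mu$ and using \eqref{E:lower}. For (b) take
$\mu'=\mu+\eta$, so that
$$
-\Ai(-\omega(k,\mu'))=\eta\,\Ai'(-\omega_m)\,\prtl_\mu\omega+O(\l^C\eta^2)\,.
$$
The differences $V_{k,\mu'}-V_{k,\mu_{km}}$ and $\phi_{k,\mu'}-\phi_{k,\mu}$ are
negligible. Dividing by $\eta$ proves (b) with
$\gamma=\frac12\mu^{-2/3}\prtl_\mu\omega$.
\end{proof}

\begin{lemma}\label{L:orth}
The gallery modes have $L^2(M)$ norm $\approx1$, and the inner product of two
distinct gallery modes is negligible.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{E:normal} and Lemma~\ref{L:green}(b) with
$w=v_{km}$. If the frequencies of two modes differ by at least $\eta^2$, the
second follows from the symmetry of $\Delta$. Otherwise we apply
Lemma~\ref{L:green}(b) to $v_{km}$, with $w$ equal to $v_{k'm'}$ or its
conjugate and $\mu=\mu_{k'm'}$. By \eqref{E:normal} and \eqref{E:phi} we are left
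with an oscillatory integral over $\Gamma$.

For the conjugate, its phase has derivative $\approx\l$ in size. For
$w=v_{k'm'}\ne v_{km}$, the phase is $k'-k$ times a smooth function with
derivative $\approx1$. In this case \eqref{E:omega} gives
$\l^{-1/3}|k-k'|\approx|\omega_m-\omega_{m'}+O(\eta^2)|$. This forces $m\ne m'$,
and then $|k-k'|\gtrsim\l^\delta$ because $m,m'\le\l^{1-3\delta}$. In both
cases integration by parts shows that the integral is $O(\l^{-\infty})$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(M)$ onto the span of the gallery
modes. It commutes with complex conjugation. By Lemma~\ref{L:orth} the modes
form a Riesz basis of their span, with uniform bounds, so $(1-\Pi)\Delta\Pi$ has
norm $O(\l^C\eta^4)$. Taking adjoints as well, we find that
\begin{equation}\label{E:comm}
\|[\Delta,\Pi]\|_{L^2\to L^2}\lesssim\l^C\eta^4\,.
\end{equation}
The next lemma expresses the completeness of the gallery modes.

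\begin{lemma}\label{L:complete}
Let $w$ be a quasimode of frequency $\mu\in[\l,2\l]$ with $\Pi w=0$. Then the
$l$th Fourier coefficient of $G=\prtl_rw|_\Gamma$ is negligible whenever
$\bigl||l|-\mu\bigr|\le\l^{1-3\delta}$.
\end{lemma}

\begin{proof}
By conjugation we may suppose that $l>0$. Let $c_1>0$ be small, and let $k$ be
an integer with $|hk-1|\le c_1\l^{-2\delta}$, where $h=\mu^{-1}$. Any $\omega_m$
within distance $1$ of $\omega(k,\mu)$ has $m\le\l^{1-3\delta}$. So one of the
two parts of Lemma~\ref{L:green} applies, and
$\langle G,\phi_{k,\mu}\rangle_\Gamma$ is negligible. Take
$\chi\in C_c^\infty(-c_1,c_1)$ equal to $1$ near $0$. Then
$$
RG=\sum_k\chi\bigl(\l^{2\delta}(hk-1)\bigr)
\langle G,\phi_{k,\mu}\rangle_\Gamma\,\phi_{k,\mu}
$$
is negligible in $L^2(\Gamma)$. By \eqref{E:phi} and Poisson summation, $R$ acts
on periodic functions on $\RR$ by the kernel
$$
h^{-1}\int e^{i(S(y,\sigma)-S(y',\sigma))/h}\,
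\chi\bigl(\l^{2\delta}(\sigma-1)\bigr)\,
A(y,\sigma,h)\overline{A(y',\sigma,h)}\,d\sigma\,.
$$
We change variables to $\xi=(S(y,\sigma)-S(y',\sigma))/(y-y')$, which has
bounded derivatives and satisfies $\prtl_\sigma\xi\approx1$, with $\xi=1$ at
$\sigma=1$. This exhibits $R$ as a semiclassical pseudodifferential operator
with symbol in the class $S_{2\delta}$ of \cite[Chapter 4]{Zw}, elliptic on
$|\xi-1|\le c\l^{-2\delta}$ for some $c>0$. By the elliptic parametrix
construction, a smooth Fourier cutoff to $|hl-1|\le\frac12c\l^{-2\delta}$ equals
$BR+O(h^\infty)$, with $B$ bounded on $L^2(\Gamma)$. Since
$\|G\|_{L^2}\lesssim\l^C$, the lemma follows.
\end{proof}

We can now define the terms in Theorem~\ref{T:split}. Put
$u_{\rm tr}=(1-\Pi)u$, and write
$\Pi f=\sum(c^+_{km}v_{km}+c^-_{km}\overline{v_{km}})$, so that
$\sum|c^\pm_{km}|^2\lesssim1$. By \eqref{E:comm} and Duhamel's formula,
$$
\Pi u(t)-\sum e^{-it\mu_{km}^2}
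\bigl(c^+_{km}v_{km}+c^-_{km}\overline{v_{km}}\,\bigr)
$$
is negligible in $L^2$ for $0\le t\le1$. It lies in the span of the gallery
modes, so it is negligible in $L^\infty$ too. If $k\notin[\l/2,4\l]$, then
$\mu_{km}$ is at distance more than $1$ from the spectrum of $f$, so $c^\pm_{km}$
is negligible, and we discard it. We let $\l\theta^3$ run through the powers of
$2$ in $[1,\l^{1-3\delta}]$, and let $U_\theta^\pm$ be the sum of the remaining
terms with coefficients $c^\pm_{km}$ and $\l\theta^3\le m<2\l\theta^3$. The
$L^\infty_tL^2_x$ bounds follow from Lemma~\ref{L:orth}.

\section{The transverse estimate}

To prove \eqref{E:tr} we regard $u_{\rm tr}$ as a solution on $\tM$ with a source
on $\Gamma$. Lemma~\ref{L:complete} says that the source avoids tangential
frequencies. We exploit this through a restriction estimate, whose proof by
Rellich's identity is in the spirit of \cite{CHT}.

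\begin{lemma}\label{L:trace}
Let $F$ be a function on $\tM$ with spectrum in $[\nu,\nu+1]$, $\nu\approx\l$,
and let $\widehat F(l)$ be the Fourier coefficients of $F|_\Gamma$. Then
$$
\sum_{||l|-\nu|\ge\frac12\l^{1-3\delta}}|\widehat F(l)|^2
\la\|F\|^2_{L^2(\tM)}\,.
$$
\end{lemma}

\begin{proof}
Let $\|F\|_{L^2}=1$ and $N=\frac14\l^{1-3\delta}$. Take a smooth $\beta$, equal
to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and
$\chi\in C_c^\infty(\RR)$ equal to $1$ near $0$. It suffices to bound the traces of
$$
w_\pm=\chi(\l^{4\delta}r)\,\beta\bigl(\pm(|D_y|-\nu)/N\bigr)F\,.
$$
The commutator of this Fourier multiplier with a smooth function is $O(N^{-1})$
on $L^2$. Hence
$$
\|w_\pm\|_{L^2}\lesssim1\,,\qquad\|\nabla w_\pm\|_{L^2}\lesssim\l\,,\qquad
\|(\Delta+\nu^2)w_\pm\|_{L^2}\la\l\,.
$$
Pairing $(\Delta+\nu^2)w_-$ with $\prtl_rw_-$ over $r>0$ and integrating by parts
gives
$$
\int_\Gamma|\prtl_rw_-|^2+\nu^2|w_-|^2-|\prtl_yw_-|^2\,dy\la\l^2\,.
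$$
The left side is $\gtrsim\l N\|w_-\|^2_{L^2(\Gamma)}$, so
$\|w_-\|_{L^2(\Gamma)}\la1$.

Next pair $(\Delta+\nu^2)w_+$ with $w_+$ over $\tM$. As $J=1+O(\l^{-4\delta})$ on
the support of $w_+$, and its $y$-frequencies are at least $\nu+N$ in size, we have
$\|J^{-1}\prtl_yw_+\|_{L^2}\ge\nu\|w_+\|_{L^2}$. It follows that
$\|\prtl_rw_+\|_{L^2}^2+\l N\|w_+\|_{L^2}^2\la\l\|w_+\|_{L^2}$, since the
difference of the squares in the previous inequality is in fact
$\gtrsim\l N\|w_+\|^2_{L^2}$. Thus $\|\prtl_rw_+\|_{L^2}\la1$, and
$\|w_+\|^2_{L^2(\Gamma)}\lesssim\|w_+\|_{L^2}\|\prtl_rw_+\|_{L^2}\la1$.
\end{proof}

By \eqref{E:comm}, $(i\prtl_t+\Delta)u_{\rm tr}$ is negligible in
$L^\infty_tL^2_x$, and $\|u_{\rm tr}(t)\|_{H^1}\lesssim\l$. Pairing the equation
with $\chi_0\prtl_ru_{\rm tr}$ and integrating by parts gives Rellich's bound
\begin{equation}\label{E:rellich}
\|\prtl_ru_{\rm tr}\|_{L^2(I\times\Gamma)}\lesssim\l\,,\qquad|I|=1\,.
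\end{equation}
Let $w$ be the extension by zero of $\psi(t)u_{\rm tr}$ to $\RR\times\tM$, and let
$G=\psi\,\prtl_ru_{\rm tr}|_\Gamma$. With $\delta_\Gamma$ denoting arclength
measure on $\Gamma$,
\begin{equation}\label{E:source}
(i\prtl_t+\Delta)w=G\,\delta_\Gamma+H\,,\qquad
\|G\|_{L^2}\lesssim\l\,,\qquad\|w\|_{L^2}+\|H\|_{L^2}\lesssim1\,.
\end{equation}
Let $\tau$ be the time frequency, normalized so that $e^{-it\tau}$ has frequency
$\tau$. Expand $f=\sum f_je_j$ in normalized eigenfunctions of $M$, with
frequencies $\mu_j$. By \eqref{E:comm}, Lemma~\ref{L:complete} applies to each
$(1-\Pi)e_j$, and this term contributes to $G$ only at $|\tau-\mu_j^2|\le1$.
Hence $\tau\approx\l^2$, and
\begin{equation}\label{E:gap}
\widehat G(\tau,l)\ \text{ is negligible if }\
\bigl||l|-\sqrt\tau\,\bigr|\le\l^{1-3\delta}-1\,.
\end{equation}

Let $\nu$ denote the spectral parameter on $\tM$. Write $w=\sum w_D$ over
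$D=\l,2\l,4\l,\dots$, where $w_\l$ is the part of $w$ with $|\tau-\nu^2|\le\l$,
and otherwise $w_D$ is the part with $D/2<|\tau-\nu^2|\le D$.

Suppose that $2\l\le D\le\l^{2-4\delta}$. For fixed $\tau$, the relevant $\nu$ are
covered by $O(D/\l)$ unit intervals, all within $O(\l^{1-4\delta})$ of
$\sqrt\tau$. We apply the dual of Lemma~\ref{L:trace} on each of them. By
\eqref{E:source} and \eqref{E:gap},
$$
\|w_D\|_{L^2}\la D^{-1}(D/\l)^{\frac12}\l=(\l/D)^{\frac12}\,.
$$
This bound is trivial for $D=\l$. Since
$\|(i\prtl_t+\Delta)w_D\|_{L^2}\le D\|w_D\|_{L^2}$, Lemma~\ref{L:free} gives
$\|w_D\|_{L^2_tL^\infty_x}\la\l^{1/2}$ for each of these $O(\log\l)$ values of $D$.

If $D>\l^{2-4\delta}$, then $w_D$ has spectrum in $[0,\Lambda]$ with
$\Lambda\la D^{1/2}$. Functions with this spectrum satisfy
$\|F\|_{L^2(\Gamma)}\lesssim\Lambda^{1/2}\|F\|_{L^2}$. By duality and Bernstein's
inequality,
$$
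\|w_D\|_{L^2_tL^\infty_x}\lesssim\Lambda\,D^{-1}\Lambda^{\frac12}\l
\la\l D^{-\frac14}\,.
$$
The sum over these $D$ is also $\la\l^{1/2}$, and \eqref{E:tr} follows.

\section{The gallery estimates}

Conjugation and time reversal exchange the two signs in \eqref{E:gal2} and
\eqref{E:gal4}. So we fix $\theta\in[\l^{-1/3},\l^{-\delta}]$ and consider sums
\begin{equation}\label{E:U}
U=\sum_{k}\ \sum_{\l\theta^3\le m<2\l\theta^3}c_{km}\,e^{-it\mu_{km}^2}\,v_{km}
\end{equation}
of gallery modes with arbitrary coefficients, whose $\ell^2$ norm we denote by
$\|c\|$. This class is invariant under time translation. For these modes
$\zeta=\omega_m\mu_{km}^{-2/3}\approx\theta^2$ and $h\lesssim\theta^3$.

\begin{lemma}\label{L:short}
If $|I|=\theta/\l$, then
$\|U\|_{L^2(I;L^\infty(M))}+\|U\|_{L^4(I\times M)}\la\|c\|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:orth} we have $\|U(t)\|_{L^2(M)}\lesssim\|c\|$, so by H\"older's
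inequality it suffices to bound the first term. Take $I=[0,\theta/\l]$ and
$\psi_I(t)=\psi(\l t/\theta)$. The formula for $v_{km}$ also makes sense on the
strip $-\theta^2\le r\le0$ of $\tM$, and $(\Delta+\mu_{km}^2)v_{km}$ is still
negligible there. We claim that for each such $r$,
\begin{equation}\label{E:strip}
\iint\psi_I^2\,\bigl(|U|^2+(\l\theta)^{-2}|\prtl_rU|^2\bigr)\,dy\,dt
\lesssim\theta^{-2}|I|\,\|c\|^2\,.
\end{equation}

Granting this, let $W=\psi_I\,\chi_1(\theta^{-2}r)\,U$, where $\chi_1$ is smooth,
equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Since
$\theta^{-4}\le\l/\theta$, we obtain on $\RR\times\tM$
$$
\|W\|_{L^2}\lesssim|I|^{\frac12}\|c\|\,,\qquad
\|(i\prtl_t+\Delta)W\|_{L^2}\lesssim|I|^{-\frac12}\|c\|\,.
$$
The spatial derivatives of $W$ of order $j$ are $O(\l^{C+j}|\psi_I|\,\|c\|)$, so
the part of $W$ with spectrum above $\l^{1+\delta}$ can be ignored.
Lemma~\ref{L:free} with $D=|I|^{-1}$ now gives the result.

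To prove \eqref{E:strip}, recall that
$\Ai(-X)=\sum_\pm X^{-1/4}e^{\pm\frac23iX^{3/2}}B_\pm(X)$, with $B_\pm$ bounded
and holomorphic for $|X|>1$, $|\arg X|<\pi/4$. On the strip
$\zeta\le{\rm Re}\,Z\lesssim\theta^2$. Hence both $v_{km}$ and
$(\l\theta)^{-1}\prtl_rv_{km}$ have the form
$$
\theta^{-1}\sum_\pm e^{i\mu\Phi_\pm(y,r,\zeta,h)}\,b_\pm\,,\qquad
\Phi_\pm={\rm Re}\,\bigl(\Theta\pm\tfrac23Z^{\frac32}\bigr)\,,
$$
where $\mu=\mu_{km}$, and the $b_\pm$ are periodic and bounded together with
their $y$-derivatives. Fix a sign. As $\prtl_yZ=O(\theta^2)$, we have
$$
\prtl_y\Phi=1+O(\theta^2)\,,\qquad
\prtl_\zeta\prtl_y\Phi=-\tfrac12\rho^2+O(\theta)\,,\qquad
\prtl_h\prtl_y\Phi=O(1)\,,
$$
and these functions have bounded $y$-derivatives. The difference $\Psi$ of the
phases $\mu\Phi$ for two modes $(k,m)$, $(k',m')$ thus satisfies
$$
\prtl_y\Psi=(1+O(\theta))(\mu-\mu')
-\bigl(\tfrac12\rho^2+O(\theta)\bigr)\mu^{\frac13}(\omega_m-\omega_{m'})\,.
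$$
Here $\mu^{1/3}|\omega_m-\omega_{m'}|\approx|m-m'|/\theta$, and the higher
$y$-derivatives of $\Psi$ are $O(|\mu-\mu'|+|m-m'|/\theta)$.

Expand the square in \eqref{E:strip}. The $t$-integral of a cross term is
$O(|I|)$, and vanishes unless $|\mu-\mu'|\lesssim\theta^{-1}$. In that case, if
$|m-m'|$ exceeds a large constant, then
$|\prtl_y\Psi|\approx|m-m'|/\theta\ge\l^\delta$, and the $y$-integral is
$O(\l^{-\infty})$. By the Cauchy--Schwarz inequality it remains to treat a single
$m$. For $m=m'$ we have $|\prtl_y\Psi|\approx|k-k'|$, so the $y$-integral is
$O((1+|k-k'|)^{-2})$, and Schur's test gives \eqref{E:strip}.
\end{proof}

Summing over $\l/\theta$ intervals proves \eqref{E:gal2}. For \eqref{E:gal4} we
need two symbol estimates. Regard $k$ as a real variable, with $m$ fixed. From
$k=\mu P(\omega_m\mu^{-2/3},\mu^{-1})$ we obtain
\begin{equation}\label{E:mu}
|\prtl_k^j(\mu_{km}-k)|\lesssim\l^{1-j}\theta^2\,,\qquad j\ge0\,.
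\end{equation}
By \eqref{E:airy}, $v_{km}$ and its derivatives are $O(\l^{-\infty})$ for
$r\ge\l^\delta\theta^2$. For $0\le r\le\l^\delta\theta^2$, Lemma~\ref{L:formal}
shows that, when $i+j\ge1$, the derivative $\prtl_y^i\prtl_k^j$ of either
$\mu(\Theta-Py)$ or $\l^{1/3}z$ is $O(\l^{1+\delta-j}\theta^2)$. Here we use that
$z+\omega_m$ is divisible by $r$. With \eqref{E:airy} and the chain rule this
yields, on all of $M$,
\begin{equation}\label{E:symbol}
|\prtl_k^j(e^{-iky}v_{km})|\lesssim\l^C(\l^\delta\theta^2)^j\,,\qquad
|\prtl_y^j(e^{-iky}v_{km})|\lesssim\l^C(\l^{1+\delta}\theta^2)^j\,.
\end{equation}

The next lemma is where dispersion along the boundary enters.

\begin{lemma}\label{L:window}
Suppose that $c_{km}=0$ unless $|k-k_0|\le\l\theta$, where $k_0\in[\l/2,4\l]$. Then
$\|U\|_{L^4([0,1]\times M)}\la(\l\theta)^{1/4}\|c\|$.
\end{lemma}

\begin{proof}
Let $\|c\|=1$, and introduce the functions on $\RR\times\Gamma$
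$$
F_m(t,y)=\sum_kc_{km}\,e^{i(ky-t\mu_{km}^2)}\,,\qquad|F|^2=\sum_m|F_m|^2\,.
$$
We first show that, for $I=[t_0,t_0+\theta/\l]$,
\begin{equation}\label{E:transfer}
\|U\|^4_{L^4(I\times M)}\la\theta^2\int_\Gamma|F(t_0,y)|^4\,dy+O(\l^{-\infty})\,.
\end{equation}
We may take $t_0=0$. Choose $\lceil\theta^{-2}\rceil$ equally spaced points
$y_j\in\Gamma$, and a partition of unity $\{\chi_j\}$ by trigonometric
polynomials of degree $O(\theta^{-2})$ such that
$|\chi_j(y)|\lesssim(1+\theta^{-2}\dist(y,y_j))^{-N}$ for every $N$. (One
periodizes translates of a Schwartz function with small Fourier support.)
Let $c^j_{km}$ be the Fourier coefficients of $\chi_jF_m(0,\cdot)$, and let $U^j$
be the corresponding sum \eqref{E:U}. Then $U=\sum U^j$. Since
$\theta^{-2}\le\l\theta$, the coefficients $c^j$ are supported in
$|k-k_0|\lesssim\l\theta$. So for a suitable $\beta\in C_c^\infty(\RR)$,
$$
U^j(t,y,r)=\frac1{2\pi}\sum_m\int_\Gamma\Bigl(\sum_k
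e^{ik(y-y'-2k_0t)}A_m(k)\Bigr)\chi_j(y')F_m(0,y')\,dy'\,,
$$
where
$$
A_m(k)=\beta\Bigl(\frac{k-k_0}{\l\theta}\Bigr)\,
e^{-it(\mu_{km}^2-2k_0k)}\,e^{-iky}v_{km}(y,r)\,.
$$
For $t\in I$, the bounds \eqref{E:mu}, \eqref{E:symbol} and $\theta^3\ge\l^{-1}$
give $|\prtl_k^NA_m|\lesssim\l^C(\l^\delta\theta^2)^N$. By Poisson summation in
$k$, we conclude that $U^j=O(\l^{-\infty})$ unless
$\dist(y,y_j+2k_0t)\le\l^{2\delta}\theta^2$. These sets have overlap $\la1$.
Lemma~\ref{L:short} therefore gives, up to $O(\l^{-\infty})$,
$$
\|U\|^4_{L^4(I\times M)}\la\sum_j\|c^j\|^4
\lesssim\sum_j\Bigl(\int|\chi_j|^2|F(0,y)|^2dy\Bigr)^2
\lesssim\theta^2\int|F(0,y)|^4dy\,,
$$
which is \eqref{E:transfer}.

Averaging \eqref{E:transfer} in $t_0$ and using Minkowski's inequality, we get
$$
\|U\|^4_{L^4([0,1]\times M)}\la
\l\theta\,\Bigl(\sum_m\|F_m\|^2_{L^4([-1,1]\times\Gamma)}\Bigr)^2+O(\l^{-\infty})\,.
$$
We finish with Zygmund's argument. Fix $m$, and write $E(k)=\mu_{km}^2$ and
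$c_k=c_{km}$. By Plancherel's theorem in $y$,
$$
\|F_m\|^4_{L^4([-1,1]\times\Gamma)}\lesssim\sum_l\int\Bigl|\psi(t)\sum_k
c_kc_{l-k}\,e^{-it(E(k)+E(l-k))}\Bigr|^2dt\,.
$$
By \eqref{E:mu}, the function $E(k)+E(l-k)$ has second derivative $4+o(1)$, and it
is symmetric about $k=l/2$. Only $O(1)$ of its values at integers can therefore
lie in any unit interval. By Plancherel's theorem in $t$, the right side is
$\lesssim\sum_{k,l}|c_kc_{l-k}|^2=(\sum_k|c_{km}|^2)^2$. This proves the lemma.
\end{proof}

Finally, let $U=U_\theta^+$. Divide $[\l/2,4\l]$ into intervals of length
$\approx\l\theta$, but at most $\l\theta$, with centers $k_\alpha$, and write
$U=\sum U_\alpha$ accordingly. Fix $r$. By \eqref{E:symbol} we may discard the
$y$-frequencies $l$ of $v_{km}$ with $|l-k|\ge\l^{1+2\delta}\theta^2$, at a cost
$O(\l^{-\infty})$. By \eqref{E:mu}, the frequencies $(\tau,l)$ of $\psi U_\alpha$
then satisfy
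$$
|l-k_\alpha|\la\l\theta\,,\qquad|\tau-l^2|\la\l^2\theta^2\,.
$$
If four such frequencies have $l_1+l_2=l_3+l_4$ and
$\tau_1+\tau_2=\tau_3+\tau_4$, then
$$
2\,|l_1-l_3|\,|l_1-l_4|=|l_1^2+l_2^2-l_3^2-l_4^2|\la\l^2\theta^2\,.
$$
So the pairs $\{l_1,l_2\}$ and $\{l_3,l_4\}$ agree up to errors $\la\l\theta$, and
the Fourier supports of the products $\psi^2U_\alpha U_{\alpha'}$ have overlap
$\la1$. We apply Plancherel's theorem in $(t,y)$ and integrate in $r$. Up to
$O(\l^{-\infty})$, this gives
$$
\|\psi U\|_{L^4(\RR\times M)}^4
\la\sum_{\alpha,\alpha'}\|\psi^2U_\alpha U_{\alpha'}\|_{L^2}^2
\le\Bigl(\sum_\alpha\|\psi U_\alpha\|^2_{L^4}\Bigr)^2\la\l\theta\,,
$$
where the last step uses Lemma~\ref{L:window} on each unit time interval. This is
\eqref{E:gal4}, and Theorems~\ref{T:split} and~\ref{T:main} are proved.\qed

\section{The bilinear estimate}

In this section $x,y$ denote points of $M$. Let $u,v$ be solutions with unit
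$L^2$ norm and with spectra in $[\l,2\l]$ and $[\mu,2\mu]$, where
$1\lesssim\mu\le\l$. We embed $M$ isometrically in a Euclidean space, and put
$$
W(x,y)=\bigl(1+\mu^2|x-y|^2\bigr)^{-\frac32}\,,\qquad
Q=\mu^2\int_0^1\!\!\iint W\,|u(t,x)|^2|v(t,y)|^2\,dx\,dy\,dt\,.
$$

We begin with weighted Bernstein inequalities. Fix $y$, and let $\|\cdot\|_W$ be
the norm of $L^2(W(x,y)\,dx)$. For $\Lambda\ge\mu$, the operator
$\cos(t\sqrt{-\Delta}/\Lambda)$ is a contraction on $L^2$ that moves supports by
at most $|t|/\Lambda$, so its weighted norm grows at most polynomially in $t$. By
Fourier inversion, $\beta(\sqrt{-\Delta}/\Lambda)$ is uniformly bounded in
$\|\cdot\|_W$ for each $\beta\in C_c^\infty(0,\infty)$. Thus, if $F$ has spectrum
in $[\Lambda,2\Lambda]$, then $\|\Delta^jF\|_W\lesssim\Lambda^{2j}\|F\|_W$ for
$j\in\ZZ$. We now integrate by parts in $\int W|\nabla F|^2$ and in
$\int W\overline F\,\Delta(\Delta^{-1}F)$, using $|\nabla W|\lesssim\mu W$. This gives
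\begin{equation}\label{E:bern}
\|\nabla F\|_W\lesssim\Lambda\|F\|_W\,,\qquad
\Lambda\|F\|_W\lesssim\|\nabla F\|_W+\mu\|F\|_W\,.
\end{equation}
Elliptic regularity on the ball of radius $\approx\mu^{-1}$ about $y$ also gives
$$
|v(t,y)|+\mu^{-1}|\nabla v(t,y)|\lesssim
\mu\sum_{j=0}^2\mu^{-2j}\|\Delta^jv(t)\|_W\lesssim\mu\|v(t)\|_W\,.
$$
Together with \eqref{E:bern}, this shows that on $[0,1]\times M$
$$
\|uv\|_{L^2}^2+\l^{-2}\|v\nabla u\|_{L^2}^2+\mu^{-2}\|u\nabla v\|_{L^2}^2\lesssim Q\,.
$$
Theorem~\ref{T:bilinear} is thus reduced to the bound
$Q\lesssim\mu^{1+\varepsilon}$, for every $\varepsilon>0$.

Let $C_0$ be a large constant. If $\l\le C_0\mu$, then since
$\mu^2\int W\,dx\lesssim1$, Theorem~\ref{T:main} yields
$$
Q\lesssim\|u\|_{L^4}^2\|v\|_{L^4}^2\lesssim\mu^{1+\varepsilon}\,.
$$

If $\l>C_0\mu$, we follow \cite{PV,Pl}. The function $w=u(t,x)v(t,y)$ solves the
Dirichlet Schr\"odinger equation on $M\times M$. For smooth real $a$ it therefore
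satisfies the virial identity
$$
\frac d{dt}\,2\,{\rm Im}\!\int\overline w\,\nabla a\cdot\nabla w
=\int4\,\nabla^2a(\nabla w,\nabla\overline w)-(\Delta^2a)|w|^2
-2\int_{\prtl(M\times M)}\prtl_na\,|\prtl_nw|^2\,,
$$
where $\prtl_n$ is the outward normal derivative. Take
$a=(\mu^{-2}+|x-y|^2)^{1/2}$. Then $|\nabla a|\lesssim1$ and
$|\Delta^2a|\lesssim\mu^3W$, and the Hessian of $a$ at a tangent vector $(X,Y)$ is
at least
$$
\mu W|X-Y|^2-C(|X|^2+|Y|^2)\,.
$$
We integrate the identity over $0\le t\le1$. The left side contributes $O(\l)$.
The boundary term contributes $O(\l^2)$, by Rellich's bound \eqref{E:rellich}
applied to $u$ and $v$ on each component of $\prtl M$. Since
$|X-Y|^2\ge\frac12|X|^2-|Y|^2$, we obtain
$$
\mu\int_0^1\!\!\iint W|\nabla u(t,x)|^2|v(t,y)|^2
\lesssim\l^2+\mu Q+\mu\int_0^1\!\!\iint W|u(t,x)|^2|\nabla v(t,y)|^2\,.
$$
By \eqref{E:bern} this implies $\l^2\mu^{-1}Q\lesssim\l^2+\mu Q$. For $C_0$ large it
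follows that $Q\lesssim\mu$, which proves Theorem~\ref{T:bilinear}.\qed

\medskip
Corollary~\ref{C:nls} now follows from Anton's criterion
\cite[Theorem 1.1]{An2}, which adapts \cite{BGT2} to Dirichlet problems. It states
that if the two bounds in Theorem~\ref{T:bilinear} hold with an exponent $s_0$,
then for $s>s_0$ the cubic equation has a solution in $C([-T,T];H^s)$, unique in a
Bourgain space $X^{s,b}_T$ with $b>\frac12$. The time $T$ depends only on a bound
for the $H^s$ norm of the data, and the flow is Lipschitz on bounded sets. The
proof in \cite[\S2]{An2} is written for the defocusing equation on a ball. It does
not use the sign of the nonlinearity, and the geometry enters only through the two
bilinear bounds, Sobolev embedding and Green's formula. See \cite[\S5]{Ji} for the
same deduction on compact surfaces with boundary.

\end{document}
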